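\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{algorithm, algpseudocode}
\usepackage{amsthm, amsmath, amssymb, mathtools}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}
\newtheorem{LMA}[THM]{Lemma}
\newtheorem{CORO}[THM]{Corollary}
\numberwithin{THM}{section}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\half}{\tfrac{1}{2}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Block Quasi-Newton Methods for Finite Sums]{Block Quasi-Newton Methods and the Complexity of Quadratic Finite Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{90C53, 90C60, 68W20}

\begin{abstract}
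We introduce a randomized quasi-Newton method, \emph{Multilevel Block Sketching}, for minimizing a sum of $m$ convex functions of $n$ variables. We show that it approximates the Hessian of the sum within a constant factor using $\wt{O}(m+n)$ Hessian-vector products with individual summands, regardless of conditioning. A sum of convex quadratics can therefore be minimized with $\wt{O}(m+n)$ gradient evaluations of summands, where earlier techniques give $\wt{O}(\min\{mn, m+n^2\})$. With a matching lower bound, this determines the randomized complexity of quadratic finite sums of condition number $\kappa$ to be $\wt{\Theta}(m + \min\{\sqrt{m\kappa}, n\})$, for all $m$, $n$ and $\kappa$. We also show that deterministic methods need $mn$ evaluations when $\kappa$ is unrestricted, and extend the method to self-concordant functions.
\end{abstract}
\maketitle

\section{Introduction}
Many large optimization problems ask for a minimizer of a \emph{finite sum} $f = f_1 + \cdots + f_m$ of convex functions on $\RR^n$. The cost of a method is usually measured by the number of \emph{queries}, each of which evaluates one summand and its gradient at one point. The basic case is that of quadratics,
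\begin{equation}\label{eq:PROBLEM}
f_i(x) = \half x^TG_ix - b_i^Tx, \qquad G_i \succeq 0, \qquad G = G_1 + \cdots + G_m \succ 0.
\end{equation}
This is also the problem that Newton's method solves at each iteration when applied to a general finite sum. A summand of rank one can be identified with a constant number of queries. The difficulty comes from summands of higher rank, which arise when $f_i$ is the loss on a batch of data, on the data of one machine, or of a model with many outputs.

If the condition number is $\kappa$, accelerated variance reduction minimizes $f$ with $\wt{O}(m + \sqrt{m\kappa})$ queries \cite{LMH, KAT}. This bound is known to be optimal in several senses. Woodworth and Srebro \cite{WS} proved a matching lower bound for all randomized methods, using smooth convex summands in a dimension much larger than the number of queries. Lan and Zhou \cite{LZ} and Arjevani and Shamir \cite{AS} proved lower bounds for restricted classes of methods. None of these results applies to a quasi-Newton method that is allowed more than $n$ queries, and so they leave open the complexity of ill-conditioned problems in a given dimension. For a single quadratic, Braverman, Hazan, Simchowitz and Woodworth \cite{BHSW} showed that the answer is $\min\{\sqrt{\kappa}, n\}$ up to logarithms. To our knowledge, the answer for $m$ quadratics has remained unknown.

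Two approaches give bounds with at most logarithmic dependence on $\kappa$. The first is to use $\wt{O}(n)$ gradients of the whole sum, as in the conjugate gradient method or a cutting plane method \cite{JLSW}, for a total of $\wt{O}(mn)$ queries. The method of Dong, Jiang, Lee, Padmanabhan and Ye \cite{DJLPY} improves on this when each summand involves few of the variables. The second approach is to sample $\wt{O}(n)$ summands according to their block leverage scores \cite{SS, CLMMPS, XYRRM}. Reading a sampled Hessian takes $n$ queries, so this leads to $\wt{O}(m+n^2)$. Finer sampling is possible if factorizations $G_i = F_i^TF_i$ are available, as they are in the communication model of \cite{GLPSWY}, but queries do not supply them. For $m = n$ and large $\kappa$, both approaches cost about $n^2$ queries.

Stochastic quasi-Newton methods \cite{BHNS, GGR} were designed to collect curvature information more cheaply, from Hessian-vector products with a few summands at a time. Gower, Goldfarb and Richt\'arik \cite{GGR} used products along a \emph{block} of directions. Gao and Goldfarb \cite{GG} developed this idea into the Block BFGS method. They filter the block through a triangular factorization of its curvature matrix, and obtain a symmetric, positive definite update that reproduces the Hessian on the remaining directions. The rates proved in \cite{BHNS, GGR} do not improve on those of first-order methods. Recent complexity bounds for quasi-Newton and lazy Hessian methods \cite{CLLZ, MP} count gradients of the whole objective, each of which costs $m$ queries here.

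In this paper, we show that block updates achieve the optimal complexity once the size of the block is made random. Our method, \emph{Multilevel Block Sketching} (MBS), makes one pass over the summands. It uses $\wt{O}(m+n)$ Hessian-vector products, with $O(n^2)$ arithmetic per product, and returns a matrix within a constant factor of $G$. It needs no information on the eigenvalues of $G$, and its cost does not depend on them. We prove a matching lower bound for all randomized methods. The complexity of problem (\ref{eq:PROBLEM}) is therefore
$$\wt{\Theta}\big(m + \min\{\sqrt{m\kappa},\, n\}\big).$$
In particular, $\wt{O}(n)$ queries suffice for $m = n$. Whenever $m \geq n$, a Newton direction costs only a polylogarithmic number of gradients of $f$. Randomization is essential, since we also prove that a deterministic method needs $mn$ queries to handle all instances.

The method rests on the following observation. Successive block updates split a Hessian into positive semidefinite pieces. If the blocks are Gaussian and double in size, the piece found by a block of size $q$ costs $O(q)$ products, and its norm is $O(1/q)$ times the trace of the Hessian. We compute this piece with probability proportional to $1/q$ and divide it by that probability. The resulting estimate is unbiased, all of its random terms are small, and each of the $O(\log n)$ block sizes has the same expected cost. A fixed block size must either miss most of a summand of high rank or pay to read all of it.

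Several ingredients come from earlier work. The curvature term of the Block BFGS update is a Nystr\"om approximation, and Lemma~\ref{RESIDUAL} follows the analysis of such approximations by Halko, Martinsson and Tropp \cite{HMT}. Sampling levels in order to remove bias is the technique of Rhee and Glynn \cite{RG}. Importance sampling of positive semidefinite terms follows Spielman and Srivastava \cite{SS}, and Lemma~\ref{EXCHANGE} is the uniform sampling argument of Cohen et al.\ \cite{CLMMPS}. Our randomized lower bound uses the Wishart technique of \cite{BHSW} and of Chewi et al.\ \cite{CDLLN}, and our deterministic one adapts an adversary from \cite{WS}.

The remaining sections are arranged as follows. Section~\ref{sec:PRELIM} fixes the model and states the probabilistic results that we use. Section~\ref{sec:ALGOS} defines MBS, and Section~\ref{sec:UPPER} bounds its error and cost. Section~\ref{sec:LOWER} proves the lower bounds. In Section~\ref{sec:NONQUAD}, we apply MBS to functions that are not quadratic.

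\section{Preliminaries}\label{sec:PRELIM}
We write $\|\cdot\|$ for the Euclidean norm and the operator norm, $\preceq$ for the semidefinite order, and $X^\dagger$ for the pseudoinverse of $X$. The column space and null space of $X$ are $\Col(X)$ and $\Null(X)$. A \emph{Gaussian matrix} has independent standard normal entries. The notation $\wt{O}$ and $\wt{\Theta}$ hides powers of logarithms of the problem parameters. All arithmetic is exact, and includes square roots and the generation of Gaussian and Bernoulli variables.

A \emph{query} $(i,x)$ returns $f_i(x)$ and $\nabla f_i(x)$. A \emph{Hessian action} is a product $G_is$. For the quadratics (\ref{eq:PROBLEM}) we have $G_is = \nabla f_i(s) - \nabla f_i(0)$, so after one query at $0$, each action with $G_i$ costs one query. We let $f_\ast$ be the minimum of $f$, and call $x$ an \emph{$\epsilon$-solution} if
$$f(x) - f_\ast \leq \epsilon\,(f(0) - f_\ast).$$
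Given $L \geq \mu > 0$, the class $\mathcal{Q}(m,n,L,\mu)$ consists of the problems (\ref{eq:PROBLEM}) with $G_i \preceq (L/m)I$ for all $i$ and $G \succeq \mu I$. Its condition number is $\kappa = L/\mu$.

We need the following standard results.

\medskip\noindent\textbf{Gaussian Bounds.} Let $\Omega$ be an $a \times q$ Gaussian matrix, let $X \succeq 0$ be of order $a$, and let $u \geq 0$. Each of the inequalities
\begin{align}
\|\Omega^Tw\| &\geq (\sqrt{q} - \sqrt{a} - u)\|w\| \quad \text{for all } w \in \RR^a, \label{eq:SMIN}\\
\|X^{1/2}\Omega\| &\leq \sqrt{\Tr X} + \sqrt{\|X\|}\,(\sqrt{q} + u) \label{eq:SMAX}
\end{align}
fails with probability at most $e^{-u^2/2}$; see \cite[Theorem II.13]{DS} and \cite[Propositions 10.1 and 10.3]{HMT}. Each of the two inequalities
\begin{equation}\label{eq:HUTCH}
\half \Tr X \leq \tfrac{1}{q}\Tr(\Omega^TX\Omega) \leq \tfrac{3}{2}\Tr X
\end{equation}
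fails with probability at most $e^{-q/32}$. This is \cite[Lemma 1]{LM} with deviation parameter $q/32$.

\medskip\noindent\textbf{Matrix Freedman Inequality} \cite{TROPP}\textbf{.} Let $Y_1,\ldots,Y_N$ be a martingale difference sequence of symmetric $n \times n$ matrices. Suppose that $\|Y_j\| \leq \rho$ and $\sum_j \EE_{j-1}[Y_j^2] \preceq vI$ almost surely, where $\EE_{j-1}$ is expectation conditional on the past. Then for $\eta > 0$,
$$\PP\Big( \big\| \textstyle\sum_j Y_j \big\| \geq \eta \Big) \leq 2n \exp\left( -\dfrac{\eta^2/2}{v + \rho\eta/3} \right).$$

\section{Multilevel Block Methods}\label{sec:ALGOS}
We first isolate the part of the Block BFGS update that we need, and then define MBS.

\subsection{Block Updates and Residuals}
For $X \succeq 0$ and a matrix $S$ whose columns are directions, define the \emph{residual}
$$X/S = X - XS(S^TXS)^\dagger S^TX.$$
In this notation, the Block BFGS update \cite{GG} of an approximation $B$ toward a Hessian $X$ is $B/S + (X - X/S)$. We call $X - X/S$ the \emph{curvature term}. It depends only on $S$ and the actions $XS$, and it agrees with $X$ on $\Col(S)$.

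\begin{LMA}\label{SCHUR}
Let $P$ be the orthogonal projection onto $\Col(X^{1/2}S)^\perp$. Then $X/S = X^{1/2}PX^{1/2}$, and
\begin{equation}\label{eq:VAR}
x^T(X/S)x = \min_y\, (x - Sy)^TX(x - Sy).
\end{equation}
Consequently $0 \preceq X/S \preceq X$ and $(X/S)S = 0$. Moreover, $(X/S)/S' = X/[S~~S']$ and $C^T(X/(C\Omega))C = (C^TXC)/\Omega$ for all matrices $S', C, \Omega$ of compatible sizes.
\end{LMA}
\begin{proof}
The projection onto $\Col(X^{1/2}S)$ is $X^{1/2}S(S^TXS)^\dagger S^TX^{1/2}$, which gives the first formula. Both sides of (\ref{eq:VAR}) then equal the squared distance from $X^{1/2}x$ to $\Col(X^{1/2}S)$. The other statements follow from (\ref{eq:VAR}).
\end{proof}

A residual $R$ of $X$ is represented by storing the matrix $X - R$. To replace $R$ by $R/s$ for one direction $s$, we compute $y = Xs - (X-R)s = Rs$ and the \emph{pivot} $s^Ty$. If the pivot is positive, we add $yy^T/(s^Ty)$ to $X - R$. If it is zero, then $Rs = 0$ and nothing changes. By Lemma~\ref{SCHUR}, a block can be processed one column at a time, at a cost of one action with $X$ and $O(n^2)$ operations per column. This is the filtering procedure of \cite{GG} with threshold zero.

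\subsection{Multilevel Block Sketching}
MBS (Algorithm~\ref{alg:MBS}) takes an accuracy $\eta \in (0,\half]$ and a failure probability $\delta \in (0,1)$. It uses the parameters
$$\Lambda = \ln(18m^2n/\delta), \qquad \beta = 4\Lambda/\eta^2, \qquad q_j = 2^j\lceil 32\Lambda \rceil \quad (j \geq 0).$$
Let $J$ be the least integer $j \geq 1$ with $q_j \geq n$, so that $J \leq \log_2(2n)$. The summands are put in random order and divided into $K = \lceil \log_2 m \rceil + 1$ groups. Group $k$ consists of the indices $m_{k-1} < i \leq m_k$, where $m_0 = 0$ and $m_k = \min\{2^{k-1}, m\}$ for $k \geq 1$. The Hessian approximation is held fixed while a group is processed.

\begin{algorithm}[ht]
\caption{Multilevel Block Sketching}\label{alg:MBS}
\begin{algorithmic}[1]
\Statex \textbf{input}: actions with $G_1,\ldots,G_m$; $\eta$, $\delta$ \hspace{2em} \textbf{output}: $B_K$
\State Relabel $G_1,\ldots,G_m$ by a uniformly random permutation
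\State $B_0 \leftarrow 0$
\For{$k = 1,\ldots,K$}
\State $B_k \leftarrow B_{k-1} + \sum_{m_{k-1} < i \leq m_k} \textsc{estimate}(G_i, B_{k-1})$
\EndFor
\end{algorithmic}
\end{algorithm}

The procedure \textsc{estimate} (Algorithm~\ref{alg:EST}) draws its directions in the metric of the current approximation $B$, which may be singular. It uses an orthonormal basis of $\Null(B)$, and an $n \times \rank(B)$ matrix $C$ with
$$\Col(C) = \Col(B), \qquad C^TBC = I.$$
These are computed once per group in $O(n^3)$ operations, by orthogonalization and a Cholesky factorization.

\begin{algorithm}[ht]
\caption{\textsc{estimate}}\label{alg:EST}
\begin{algorithmic}[1]
\Statex \textbf{input}: actions with $X \succeq 0$; a matrix $B \succeq 0$ \hspace{2em} \textbf{output}: $Z$
\State $R_0 \leftarrow X$
\Repeat
\State Draw a standard Gaussian vector $s$ in $\Null(B)$
\State $\sigma \leftarrow s^TR_0s$, \quad $R_0 \leftarrow R_0/s$
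\Until{$\sigma = 0$}
\For{$j = 0,\ldots,J$}
\State $S_j \leftarrow C\Omega_j$, where $\Omega_j$ is a $\rank(B) \times q_j$ Gaussian matrix \label{line:DRAW}
\State $t_j \leftarrow \Tr(S_j^TR_jS_j)/q_j$, \quad $R_{j+1} \leftarrow R_j/S_j$ \label{line:UPD}
\State \textbf{if} $j = J$, or $j \geq 1$ and $t_j \leq q_j$, \textbf{then} set $h \leftarrow j$ and leave the loop
\EndFor
\For{$j = h+1,\ldots,J$}
\State $p_j \leftarrow \min\{1,\, 640\,\beta\, t_h/q_j\}$
\State $\xi_j \leftarrow 1$ with probability $p_j$, and $\xi_j \leftarrow 0$ otherwise
\EndFor
\State Perform lines \ref{line:DRAW} and \ref{line:UPD} for $j = h+1,h+2,\ldots$, up to the last $j$ with $\xi_j = 1$, if any
\State $Z \leftarrow X - R_{h+1} + \sum_{j > h,\, \xi_j = 1} (R_j - R_{j+1})/p_j$
\end{algorithmic}
\end{algorithm}

The first loop recovers the curvature of $X$ in directions where $B$ has none. The second loop doubles the block size until the estimated trace $t_j$ of the residual is at most $q_j$. This removes the directions in which $X$ is large compared with $B$. The curvature terms $\Delta_j = R_j - R_{j+1}$ of the later blocks are then sampled by independent coins $\xi_j$. The same actions $XS_j$ give both $t_j$ and $R_{j+1}$. Every term of $Z$ is positive semidefinite, and hence so is every $B_k$.

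\section{Accuracy and Cost of Multilevel Block Sketching}\label{sec:UPPER}
In this section we analyze MBS under the following assumption alone.

\medskip\noindent\textbf{Assumption 1.} The matrices $G_1,\ldots,G_m$ are symmetric and positive semidefinite, and $G$ is their sum.

\begin{THM}\label{MAIN}
Under Assumption 1, the output $B$ of MBS satisfies
$$(1-\eta)G \preceq B \preceq (1+\eta)G$$
with probability at least $1-\delta$. The expected number of Hessian actions is
$$O\big(m\Lambda + \eta^{-2}\,n\Lambda\log(2m)\log(2n)\big).$$
The method uses $O(n^2)$ arithmetic operations per action, and $O(n^3\log(2m))$ further operations.
\end{THM}

We first bound the residual left by a Gaussian block. For $X \succeq 0$ with eigenvalues $\lambda_i$, and for $\theta > 0$, let $\varphi_\theta(X) = \sum_i \min\{\lambda_i, \theta\}$. Note that $\varphi_\theta$ is monotone in the semidefinite order.

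\begin{LMA}\label{RESIDUAL}
Let $\Omega$ be a Gaussian matrix with $q \geq 16\varphi_\theta(X)/\theta$ columns. With probability at least $1 - 3e^{-q/32}$,
$$\|X/\Omega\| \leq 10\,\theta \qquad \text{and} \qquad \Tr(X/\Omega) \leq 7\varphi_\theta(X).$$
\end{LMA}
\begin{proof}
By rotation invariance we may take $X$ to be diagonal, with a block $X_1$ containing the eigenvalues greater than $\theta$ and a block $X_2$ containing the others. Partition the rows of $\Omega$ into $\Omega_1$ and $\Omega_2$ accordingly. The order of $X_1$ is at most $\varphi_\theta(X)/\theta \leq q/16$. Also $\|X_2\| \leq \theta$ and $\Tr X_2 \leq \varphi_\theta(X) \leq q\theta/16$. Apply (\ref{eq:SMIN}) and (\ref{eq:SMAX}) with $u = \sqrt{q}/4$, and the upper bound in (\ref{eq:HUTCH}). With the stated probability,
$$\|\Omega_1^Tw\| \geq \half\sqrt{q}\,\|w\| \text{ for all } w, \qquad \|X_2^{1/2}\Omega_2\| \leq \tfrac{3}{2}\sqrt{q\theta}, \qquad \Tr(\Omega_2^TX_2\Omega_2) \leq \tfrac{3}{2}q\Tr X_2.$$
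Let $P$ be the projection onto $\Col(X^{1/2}\Omega)^\perp$. Every $z = (z_1,z_2)$ in $\Col(P)$ satisfies $\Omega_1^TX_1^{1/2}z_1 = -\Omega_2^TX_2^{1/2}z_2$, and therefore
\begin{equation}\label{eq:TAIL}
z^TXz \leq z_2^TX_2z_2 + \frac{4}{q}\|\Omega_2^TX_2^{1/2}z_2\|^2.
\end{equation}
The right side is at most $(\theta + 9\theta)\|z\|^2$, so $\|PXP\| \leq 10\theta$. Summing (\ref{eq:TAIL}) over an orthonormal basis of $\Col(P)$ gives $\Tr(PXP) \leq \Tr X_2 + 6\Tr X_2$. By Lemma~\ref{SCHUR}, $X/\Omega$ and $PXP$ have the same nonzero eigenvalues.
\end{proof}

The next three lemmas concern a single call \textsc{estimate}$(X,B)$. For the analysis, we suppose that $\Omega_0,\ldots,\Omega_J$ are all drawn before the coins, so that $R_0,\ldots,R_{J+1}$ and $t_0,\ldots,t_J$ are always defined. Put
$$\wh{R}_j = C^TR_jC, \qquad \varphi = \varphi_1(\wh{R}_0),$$
and let $r$ be the rank of the quadratic form of $X$ restricted to $\Null(B)$. By Lemma~\ref{SCHUR}, $\wh{R}_{j+1} = \wh{R}_j/\Omega_j \preceq \wh{R}_j$.

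In the first loop, each positive pivot lowers the rank of the restricted form by one. As long as that form is nonzero, the pivot is positive almost surely. Thus the loop almost surely ends after $r+1$ actions, with
\begin{equation}\label{eq:R0}
x^TR_0x = \min_{z \in \Null(B)} (x+z)^TX(x+z).
\end{equation}
In that case every $R_j$ vanishes on $\Null(B)$. Writing a vector as $Cw + z$ with $z \in \Null(B)$, we see that $R_j \preceq \|\wh{R}_j\|B$. Since $q_J \geq n$, the columns of $S_J$ almost surely span $\Col(B)$, and then $R_{J+1} = 0$.

We say that the call is \emph{regular} if these events of probability one occur and, for $0 \leq j \leq J$,
\begin{enumerate}
\item[(a)] $\half \Tr\wh{R}_j \leq t_j \leq \tfrac{3}{2}\Tr\wh{R}_j$,
\item[(b)] $\|\wh{R}_{j+1}\| \leq 160\Tr(\wh{R}_j)/q_j$,
\item[(c)] if $q_j \geq 16\varphi$, then $\Tr\wh{R}_{j+1} \leq 7\varphi$.
\end{enumerate}
Regularity does not depend on the coins.

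\begin{LMA}\label{REGULAR}
A call is regular with probability at least $1 - 16e^{-\Lambda}$.
\end{LMA}
\begin{proof}
Condition on $R_j$, which is independent of $\Omega_j$. All three properties are trivial if $\wh{R}_j = 0$. Otherwise (a) is (\ref{eq:HUTCH}), and (b) is Lemma~\ref{RESIDUAL} with $\theta = 16\Tr(\wh{R}_j)/q_j$. Property (c) is Lemma~\ref{RESIDUAL} with $\theta = 1$, since $\varphi_1(\wh{R}_j) \leq \varphi$. The total probability of failure is at most $8\sum_{j \geq 0} e^{-2^j\Lambda} \leq 16e^{-\Lambda}$.
\end{proof}

The cost of a call is governed by the \emph{leverage} of $X$ with respect to $B$,
$$\ell(X,B) = \Tr\big(X(X+B)^\dagger\big).$$

\begin{LMA}\label{LEVERAGE}
In a regular call, $r + \varphi \leq 2\ell(X,B)$.
\end{LMA}
\begin{proof}
Let $y = BCu$. Since $y \in \Col(X+B)$,
$$y^T(X+B)^\dagger y = \max_x \big\{ 2y^Tx - x^T(X+B)x \big\}.$$
Write $x = Cw + z$ with $z \in \Null(B)$, and maximize over $z$ using (\ref{eq:R0}). This gives
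$$y^T(X+B)^\dagger y = \max_w \big\{ 2u^Tw - w^T(\wh{R}_0 + I)w \big\} = u^T(\wh{R}_0+I)^{-1}u.$$
As $B = (BC)(BC)^T$, it follows that $\Tr(B(X+B)^\dagger) = \Tr((\wh{R}_0+I)^{-1})$. We also have $\rank(X+B) = \rank(B) + r$. Hence, if $\lambda_i$ are the eigenvalues of $\wh{R}_0$,
\[
\ell(X,B) = \rank(X+B) - \Tr\big(B(X+B)^\dagger\big) = r + \sum_i \frac{\lambda_i}{1+\lambda_i} \geq r + \frac{\varphi}{2}. \qedhere
\]
\end{proof}

\begin{LMA}\label{CALL}
Every call uses $O(n + \Lambda)$ actions. A regular call has the following properties.
\begin{enumerate}
\item If $j > h$ and $p_j < 1$, then $\Delta_j \preceq (p_j/\beta)B$.
\item $Z - X = \sum_{j > h,\, 0 < p_j < 1} (\xi_j/p_j - 1)\Delta_j$.
\item The number of actions, averaged over the coins, is $O(\Lambda + \beta J\,\ell(X,B))$.
\end{enumerate}
\end{LMA}
\begin{proof}
The first loop uses at most $n+1$ actions. All of the blocks together use fewer than $2q_J \leq 4\max\{q_0, n\}$.

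Suppose that the call is regular, and let $h < j \leq J$. By (b) and then (a),
$$\|\wh{R}_j\| \leq \frac{160\Tr\wh{R}_{j-1}}{q_{j-1}} \leq \frac{320\Tr\wh{R}_h}{q_j} \leq \frac{640\,t_h}{q_j}.$$
If $p_j < 1$, the last quantity is $p_j/\beta$. Since $\Delta_j \preceq R_j \preceq \|\wh{R}_j\|B$, this proves (1). In particular, $\Delta_j = 0$ if $p_j = 0$. Since $R_{J+1} = 0$, we have $R_{h+1} = \sum_{j>h}\Delta_j$, and (2) follows.

For (3), observe that if $1 \leq j \leq J$ and $q_{j-1} \geq 16\varphi$, then (a) and (c) give
\begin{equation}\label{eq:STOP}
t_j \leq \tfrac{3}{2}\cdot 7\varphi \leq 11\varphi \leq q_j,
\end{equation}
so that $h \leq j$. Thus either $h = 1$ or $q_{h-2} < 16\varphi$, and in both cases $q_h \leq \max\{2q_0, 64\varphi\}$. The first two loops therefore use at most $r + 1 + 4q_0 + 128\varphi$ actions.

If $h = J$, there are no further actions. If $h < J$, we claim that $t_h \leq 32\varphi$. This follows from (\ref{eq:STOP}) when $q_{h-1} \geq 16\varphi$, and otherwise from $t_h \leq q_h = 2q_{h-1}$. Computing the blocks up to level $j$ takes fewer than $2q_j$ actions. The expected number of further actions is therefore at most
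$$\sum_{j>h} 2p_jq_j \leq 1280\,\beta J\,t_h = O(\beta J\varphi).$$
Lemma~\ref{LEVERAGE} now gives (3).
\end{proof}

We return to Algorithm~\ref{alg:MBS}. From here on, $G_i$ denotes the $i$-th matrix after relabeling. Let $T_k = \sum_{i \leq m_k} G_i$, so that $T_0 = 0$ and $T_K = G$. We call $B_k$ \emph{accurate} if $(1-\eta)T_k \preceq B_k \preceq (1+\eta)T_k$. A call is \emph{good} if it is regular and its input $B_{k-1}$ is accurate.

\begin{LMA}\label{ACCURATE}
With probability at least $1 - \delta/m$, every call is good and $B_K$ is accurate.
\end{LMA}
\begin{proof}
Condition on the permutation. We reveal the remaining randomness one call at a time, first the Gaussian variables of the call and then its coins in order. Whether a call is good is known before any of its coins is revealed. So are its probabilities $p_j$ and its matrices $\Delta_j$.

Fix $k$, and let $E_k$ be the sum of the terms $(\xi_j/p_j - 1)\Delta_j$ in Lemma~\ref{CALL}(2) over all good calls in groups $1,\ldots,k$. Let $V = (T_k^\dagger)^{1/2}$. The matrices $(\xi_j/p_j - 1)V\Delta_jV$ form a martingale difference sequence, which we pad with zeros to a fixed length. The input $B$ of each of these calls satisfies $B \preceq \frac{3}{2}T_k$. Lemma~\ref{CALL}(1) thus gives
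$$V\Delta_jV/p_j \preceq \rho I, \qquad \rho = \frac{3}{2\beta}.$$
Each difference therefore has norm at most $\rho$, and its conditional second moment is
$$(1/p_j - 1)(V\Delta_jV)^2 \preceq \rho\, V\Delta_jV.$$
The matrices $\Delta_j$ of the call for $G_i$ sum to at most $G_i$. Hence the second moments sum to at most $\rho\, VT_kV \preceq \rho I$. By the matrix Freedman inequality and $\eta \leq \half$,
$$\PP(\|VE_kV\| \geq \eta) \leq 2n\exp(-2\beta\eta^2/7) \leq 2ne^{-\Lambda}.$$
The columns of $E_k$ lie in $\Col(T_k)$, so outside this event $-\eta T_k \preceq E_k \preceq \eta T_k$.

We have $K \leq m$. By Lemma~\ref{REGULAR}, all calls are regular and these bounds on $E_k$ hold for all $k$, except with probability $(16m + 2nK)e^{-\Lambda} \leq \delta/m$. Suppose that this is the case. The matrix $B_0$ is accurate. If $B_0,\ldots,B_{k-1}$ are accurate, then every call in the first $k$ groups is good, so $B_k - T_k = E_k$ and $B_k$ is accurate. The lemma follows by induction.
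\end{proof}

\begin{LMA}\label{EXCHANGE}
For each $k$, $\;\EE \sum_{m_{k-1} < i \leq m_k} \ell(G_i, T_{k-1}) \leq n$.
\end{LMA}
\begin{proof}
Fix $i$ in group $k$ and let $M = T_{k-1} + G_i$. The $m_{k-1}+1$ numbers $\Tr(G_aM^\dagger)$, for $a \in \{1,\ldots,m_{k-1}\} \cup \{i\}$, are exchangeable and sum to $\rank(M) \leq n$. Thus $\EE\,\ell(G_i,T_{k-1}) \leq n/(m_{k-1}+1)$. The group has at most $m_{k-1}+1$ members.
\end{proof}

We can now combine these estimates.

\begin{proof}(of Theorem~\ref{MAIN})
The accuracy of $B$ is Lemma~\ref{ACCURATE}, and the arithmetic was counted in Section~\ref{sec:ALGOS}. It remains to count actions. Each call fails to be good with probability at most $1/m$. By Lemma~\ref{CALL}, such calls contribute $O(n+\Lambda)$ actions in expectation.

Consider a good call for $G_i$ in group $k$. The matrices $G_i + B_{k-1}$ and $G_i + T_{k-1}$ have the same column space, and $G_i + B_{k-1} \succeq \half(G_i + T_{k-1})$. Therefore $\ell(G_i,B_{k-1}) \leq 2\ell(G_i,T_{k-1})$. By Lemma~\ref{CALL}(3), the cost of the call, averaged over its coins, is $O(\Lambda + \beta J\,\ell(G_i,T_{k-1}))$. This bound depends only on the permutation. Summing over $i$ and applying Lemma~\ref{EXCHANGE}, we find that the good calls use $O(m\Lambda + \beta JKn)$ actions in expectation.
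\end{proof}

\begin{CORO}\label{SOLVE}
Let $0 < \epsilon < 1$. For every problem (\ref{eq:PROBLEM}), an $\epsilon$-solution can be found with probability at least $1-\delta$ using an expected number of queries
$$O\big(m\Lambda + n\Lambda^3 + m\log(1/\epsilon)\big).$$
No bounds on the eigenvalues of the $G_i$ or of $G$ are required.
\end{CORO}
\begin{proof}
Run MBS with $\eta = \half$, and stop if its output $B$ is singular. Otherwise iterate $x \leftarrow x - \frac{3}{4}B^{-1}\nabla f(x)$ from $x = 0$, at a cost of $m$ queries per step. If $B$ is accurate, the eigenvalues of $G^{1/2}B^{-1}G^{1/2}$ lie in $[\frac{2}{3},2]$, so $\|I - \frac{3}{4}G^{1/2}B^{-1}G^{1/2}\| \leq \half$. Each step then divides $f(x) - f_\ast$ by at least $4$, and $\lceil \log_4(1/\epsilon) \rceil$ steps suffice.
\end{proof}

\section{Optimality of Multilevel Block Sketching}\label{sec:LOWER}
In this section we show that, up to logarithmic factors, no method improves on the better of MBS and accelerated variance reduction. The lower bound places no restriction on how a method selects its queries or what it computes.

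\begin{THM}\label{LOWER}
There is an absolute constant $c > 0$ with the following property. If a randomized method finds a $10^{-5}$-solution with probability at least $\frac{2}{3}$ for every problem in $\mathcal{Q}(m,n,L,\mu)$, then on some problem in this class its expected number of queries is at least $c\,(m + \min\{\sqrt{m\kappa}, n\})$.
\end{THM}

The hard problem consists of $m$ independent copies of a problem in $k$ variables. Let $\mathcal{W}_N$ be the Wishart law of $\Omega^T\Omega$, where $\Omega$ is an $N \times k$ Gaussian matrix. We use the classical formula $\EE\, W^{-1} = I/(N-k-1)$, valid for $W \sim \mathcal{W}_N$ with $N \geq k+2$ \cite{MUIR}. Define
$$\gamma_W(u) = 2u_1 - u^T(W + I/k)u, \qquad \gamma_W^\ast = \max_u \gamma_W(u) = \big[(W+I/k)^{-1}\big]_{11}.$$

\begin{LMA}\label{WISHART}
There are absolute constants $c_0 > 0$ and $k_0$ such that the following hold for $k \geq k_0$ and $W \sim \mathcal{W}_{k-1}$.
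\begin{enumerate}
\item $\PP(\|W\| > 16k) \leq 0.01$, $\;\PP(\gamma_W^\ast < \frac{1}{100}) \leq 0.08$, and $\EE\,\gamma_W^\ast \leq 4$.
\item For any randomized method, the probability that it computes at most $c_0k$ products with $W$ and returns a vector $u$ with $\gamma_W(u) \geq \frac{1}{200}$ is at most $0.04$.
\end{enumerate}
\end{LMA}
\begin{proof}
By (\ref{eq:SMAX}), $\PP(\|W\| > 16k) \leq e^{-2k}$. The null space of $W$ is spanned by a uniformly distributed unit vector $v$, and $\gamma_W^\ast \geq kv_1^2$. For $k \geq 3$ the density of $v_1$ is at most $\sqrt{k/(2\pi)}$, so $\PP(kv_1^2 < \frac{1}{100}) \leq 0.2/\sqrt{2\pi} \leq 0.08$.

Adding three Gaussian rows to $\Omega$ gives a matrix $W' \sim \mathcal{W}_{k+2}$ that differs from $W$ by a term of rank three. By interlacing, $\Tr((W+I/k)^{-1}) \leq 3k + \Tr((W')^{-1})$, and the right side has expectation $4k$. The diagonal entries of $(W+I/k)^{-1}$ are identically distributed, which proves (1).

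For (2), first let $W \sim \mathcal{W}_{k-1+b}$ with $b = 10002$. Then $\EE\,\gamma_W^\ast \leq \EE\,[W^{-1}]_{11} = 10^{-4}$, so the event in (2) has probability at most $0.02$. The method can evaluate $\gamma_W(u)$ with one more product. By Lemma~\ref{VIEW} in Appendix~\ref{appdx:WISHART}, replacing $\mathcal{W}_{k-1+b}$ by $\mathcal{W}_{k-1}$ changes the probability of the event by at most $b\sqrt{(c_0k+1)/(2k)}$. This is at most $0.02$ if $c_0$ is small and $k_0$ is large.
\end{proof}

\begin{proof}(of Theorem~\ref{LOWER})
Suppose that the expected number of queries is at most $Q$ on every problem in the class.

We first show that $Q \geq m/36$. Let every summand be $\mu\|x\|^2/(2m)$, and add $\pm x_1$ to one of them, with the index and the sign chosen uniformly. A $10^{-5}$-solution determines the sign. The special summand is queried with probability at most $\frac{1}{6}$ during the first $m/6$ queries, and more than $m/6$ queries are made with probability at most $6Q/m$. The probability of success is thus at most $\half + \half(\frac{1}{6} + 6Q/m)$, which is less than $\frac{2}{3}$ if $Q < m/36$.

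Now let $k = \lfloor \min\{n/m, \sqrt{\kappa/(17m)}\} \rfloor$. If $k < k_0$, then $\min\{\sqrt{m\kappa},n\} = O(m)$ and we are done. Otherwise it suffices to prove that $Q > c_0mk/100$. Assume the contrary.

Draw $W_1,\ldots,W_m$ independently from $\mathcal{W}_{k-1}$, each conditioned on $\|W_i\| \leq 16k$. Let $x^{(1)},\ldots,x^{(m)}$ be disjoint blocks of $k$ coordinates of $x$, and set
$$f_i(x) = -\half\gamma_{W_i}(x^{(i)}).$$
If any coordinates remain, add half their squared norm to $f_1$. Then $G_i \preceq 17kI$ and $G \succeq I/k$. Since $17mk^2 \leq \kappa$, the problem belongs to $\mathcal{Q}(m,n,L,\mu)$ after multiplication by $\mu k$. This scaling has no effect on the argument. A query to $f_i$ can be answered with one product with $W_i$.

Let $x$ be the output, and call block $i$ \emph{solved} if $\gamma_{W_i}^\ast - \gamma_{W_i}(x^{(i)}) < \frac{1}{200}$. If block $i$ is solved, then one of three events occurs:
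\begin{enumerate}
\item[(i)] $\gamma_{W_i}^\ast < \frac{1}{100}$;
\item[(ii)] $f_i$ is queried at most $c_0k$ times and $\gamma_{W_i}(x^{(i)}) \geq \frac{1}{200}$;
\item[(iii)] $f_i$ is queried more than $c_0k$ times.
\end{enumerate}
Regard the other matrices as part of the randomness of the method. By Lemma~\ref{WISHART}, allowing for the conditioning on $\|W_i\|$, the probability of (i) or (ii) is at most $0.12/0.99 < 0.13$. The probabilities of (iii) sum over $i$ to at most $Q/(c_0k) \leq m/100$. The expected number of solved blocks is therefore at most $0.14m$, and at least $m/2$ blocks are solved with probability at most $0.28$.

Similarly, $\EE\sum_i \gamma_{W_i}^\ast \leq 5m$, so this sum exceeds $100m$ with probability at most $0.05$. With probability at least $0.67$ we thus have
$$\frac{f(x) - f_\ast}{f(0) - f_\ast} \geq \frac{\sum_i \big(\gamma_{W_i}^\ast - \gamma_{W_i}(x^{(i)})\big)}{\sum_i \gamma_{W_i}^\ast} \geq \frac{m/400}{100m} > 10^{-5}.$$
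This contradicts the assumed probability of success.
\end{proof}

\begin{CORO}\label{COMPLEXITY}
For $\epsilon \leq 10^{-5}$, the expected number of queries needed to find an $\epsilon$-solution on $\mathcal{Q}(m,n,L,\mu)$ with probability $\frac{2}{3}$ is $m + \min\{\sqrt{m\kappa},n\}$, up to factors polylogarithmic in $m$, $n$ and $1/\epsilon$.
\end{CORO}
\begin{proof}
The lower bound is Theorem~\ref{LOWER}. If $n \leq \sqrt{m\kappa}$, the upper bound is Corollary~\ref{SOLVE}. Otherwise we use the accelerated method of \cite{LMH}. It reaches expected relative error $\epsilon/3$ with $m + \sqrt{m\kappa}$ queries, up to factors polylogarithmic in $m$, $\kappa$ and $1/\epsilon$. Here $\kappa < n^2$, and Markov's inequality gives the required probability.
\end{proof}

A deterministic method can recover every summand with $m(n+1)$ queries. The next theorem shows that it can do almost no better on the class covered by Corollary~\ref{SOLVE}.

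\begin{THM}\label{DET}
Let $\epsilon < 1$. A deterministic method that finds an $\epsilon$-solution of every problem (\ref{eq:PROBLEM}) makes at least $mn$ queries on some problem.
\end{THM}
\begin{proof}
Fix $b \neq 0$ and let $b_i = b/m$. An adversary answers the first $mn-1$ queries according to matrices $G_i$, which start at zero and grow over time. Let $\mathcal{N} = \Null(\sum_i G_i)$, let $V_i$ be the span of the points at which $f_i$ has been queried, and let $e_i = \dim(V_i \cap \mathcal{N})$. The adversary maintains two properties: some $e_i$ is zero, and $b$ is not orthogonal to $\mathcal{N}$.

A query to $f_i$ raises $e_i$ by at most one. If some $e_j$ is still zero, the adversary simply answers. Otherwise, let $V_i'$ be the value of $V_i$ before the query. Then $V_i' \cap \mathcal{N} = \{0\}$, so every linear functional on $\mathcal{N}$ has the form $z \mapsto a^Tz$ with $a \perp V_i'$. Provided that $\dim\mathcal{N} \geq 2$, a generic functional vanishes identically on none of the subspaces $V_j \cap \mathcal{N}$ and is not a multiple of $z \mapsto b^Tz$. The adversary adds the corresponding matrix $aa^T$ to $G_i$, and then answers. Earlier answers remain valid because $a \perp V_i'$. This change lowers $\dim\mathcal{N}$ and every $e_j$ by one, and both properties hold afterwards.

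Each change lowers $\sum_j e_j$ by $m$, so the $p$-th change is called for only after at least $pm$ queries. Hence $p \leq n-1$, and before that change we indeed have $\dim\mathcal{N} = n-p+1 \geq 2$.

When the method stops, or after $mn-1$ answers, choose $i$ with $e_i = 0$. Add $t\Pi$ to $G_i$, where $t > 0$ and $\Pi$ is the orthogonal projection onto $V_i^\perp$. This preserves all answers and makes $G$ positive definite. If the method has not stopped, it makes at least $mn$ queries on this problem. If it has stopped with output $x$, then $f(0) - f(x) \leq b^Tx$. On the other hand, for a unit vector $z \in \mathcal{N}$ with $b^Tz \neq 0$, we have $f(0) - f_\ast \geq (b^Tz)^2/(2t)$. Thus $x$ is not an $\epsilon$-solution when $t$ is small.
\end{proof}

\subsection*{Remarks}
\begin{enumerate}
\item Theorem~\ref{LOWER} is proved at constant accuracy. It does not show that the factor $\log(1/\epsilon)$ in Corollary~\ref{SOLVE} is necessary, and we have not determined the best powers of $\Lambda$.
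\item The adversary in Theorem~\ref{DET} uses arbitrarily large condition numbers. The theorem shows that a deterministic method cannot match Corollary~\ref{SOLVE}, but it does not give the deterministic complexity for each fixed $\kappa$.
\end{enumerate}

\section{Multilevel Block Sketching for Non-Quadratic Optimization}\label{sec:NONQUAD}
Theorem~\ref{MAIN} applies to the Hessians $G_i = \nabla^2 f_i(x)$ of any twice differentiable convex summands. In this section we assume, as in \cite{BHNS, GGR}, that both gradients and Hessian actions of the summands are available. We illustrate the consequences with the damped Newton method.

\medskip\noindent\textbf{Assumption 2.}
\begin{enumerate}
\item The $f_i$ are convex and twice differentiable on a common open convex domain.
\item Their sum $f$ is standard self-concordant on this domain in the sense of \cite{NEST}, has a positive definite Hessian, and attains its minimum.
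\end{enumerate}
\medskip

At the $k$-th iterate $x$, run MBS on the Hessians at $x$ with $\eta = \half$ and failure probability $\delta/(2k^2)$. With $B$ the output and $g = \nabla f(x)$, take the step
\begin{equation}\label{eq:STEP}
x \leftarrow x - \frac{B^{-1}g}{4(1+\nu)}, \qquad \nu = \sqrt{g^TB^{-1}g}.
\end{equation}
The method stops if $B$ is singular or the step leaves the domain. Neither happens when $B$ is accurate.

\begin{THM}\label{NEWTON}
Let Assumption 2 hold, let $0 < \epsilon < 1$, and let $x_1$ be the starting point. With probability at least $1-\delta$, the iteration (\ref{eq:STEP}) reaches a point with $f(x) - f_\ast \leq \epsilon$ within
$$N = \lceil 48(f(x_1) - f_\ast) \rceil + \lceil 18\ln(1/\epsilon) \rceil$$
steps. These steps use $mN$ gradients of summands and, in expectation, $O(N(m+n)\log^3(2mnN/\delta))$ Hessian actions.
\end{THM}
\begin{proof}
By Theorem~\ref{MAIN}, the cost is as stated, and with probability at least $1-\delta$ every $B$ satisfies $\half G \preceq B \preceq \frac{3}{2}G$, where $G = \nabla^2 f(x)$. We use two standard facts \cite{NEST}, \cite[Section 9.6]{BV}. If $s^TGs \leq \frac{1}{4}$, then $x+s$ is in the domain and $f(x+s) \leq f(x) + g^Ts + s^TGs$. If $g^TG^{-1}g \leq 0.68^2$, then $f(x) - f_\ast \leq g^TG^{-1}g$.

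Let $t = 1/(4(1+\nu))$. The step $s = -tB^{-1}g$ satisfies $s^TGs \leq 2t^2\nu^2 \leq \frac{1}{8}$. It therefore lowers $f$ by at least
$$t\nu^2 - 2t^2\nu^2 \geq \frac{\nu^2}{8(1+\nu)}.$$
If $\nu \geq \half$, this is at least $\frac{1}{48}$, so there are at most $48(f(x_1) - f_\ast)$ such steps. If $\nu < \half$, then $g^TG^{-1}g \leq \frac{3}{2}\nu^2 \leq \frac{3}{8}$, and so $f(x) - f_\ast \leq \frac{3}{2}\nu^2 < 1$. In this case $f$ falls by at least $\nu^2/12 \geq (f(x) - f_\ast)/18$. After $\lceil 18\ln(1/\epsilon) \rceil$ steps of the second kind, $f(x) - f_\ast \leq \epsilon$.
\end{proof}

Forming the Hessian from its summands takes $mn$ actions per step, so MBS saves a factor of $\min\{m,n\}$ up to logarithms. An accurate matrix $B$ also satisfies $\half(G + \lambda I) \preceq B + \lambda I \preceq \frac{3}{2}(G + \lambda I)$ for every $\lambda \geq 0$. One run of MBS thus preconditions all of the regularized Newton systems at a given point.

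\section{Concluding Remarks}
We have determined the randomized query complexity of convex quadratic finite sums in every dimension, up to logarithmic factors. In the ill-conditioned case, the number of summands and the dimension enter additively, and the optimal bound is attained by block quasi-Newton updates of random size. Our analysis assumes exact arithmetic, and in particular an exact test for a zero pivot. We have not optimized the constants or carried out numerical experiments. A floating point implementation would need a positive filtering threshold, as in \cite{GG}, and it would be useful to know how that threshold should be chosen. For non-quadratic problems, it is also natural to ask how much of the approximation can be reused from one iterate to the next.

\appendix
\section{Adaptive Products with a Wishart Matrix}\label{appdx:WISHART}
The following lemma rests on the fact, used in \cite{BHSW, CDLLN}, that the residual of a Wishart matrix after adaptive products is again Wishart. The \emph{view} of a method consists of its internal randomness and the answers it receives.

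\begin{LMA}\label{VIEW}
Let $k \geq 4$, $q \leq k/2$, and let $b$ be a positive integer. For any randomized method that computes at most $q$ adaptive products with $W$, the laws of its view under $W \sim \mathcal{W}_{k-1}$ and under $W \sim \mathcal{W}_{k-1+b}$ are within total variation distance $b\sqrt{q/(2k)}$.
\end{LMA}
\begin{proof}
We may assume that $q$ is an integer and that the method uses exactly $q$ orthonormal vectors $v_1,\ldots,v_q$. Let $W \sim \mathcal{W}_N$ with $N \geq k-1$. Let $E_j$ be the orthogonal complement of $v_1,\ldots,v_{j-1}$, and let $R_j = W/[v_1 \cdots v_{j-1}]$. The matrix $W - R_j$ is determined by the first $j-1$ answers, so learning $Wv_j$ is equivalent to learning $R_jv_j$.

We claim that, given the view so far, $R_j$ is a Wishart matrix on $E_j$ with $N-j+1$ degrees of freedom. This holds for $j = 1$. If it holds for $j$, write $R_j = \Omega^T\Omega$ with $\Omega$ Gaussian on $E_j$. Let $z = \Omega v_j$, and let $\Omega'$ be the restriction of $\Omega$ to $E_{j+1}$, which is independent of $z$. Put $\sigma_j = \|z\|^2$ and $\zeta_j = (\Omega')^Tz/\|z\|$. Then
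$$R_jv_j = \sigma_jv_j + \sqrt{\sigma_j}\,\zeta_j, \qquad R_{j+1} = (\Omega')^T(I - zz^T/\sigma_j)\,\Omega'.$$
By rotation invariance, $\sigma_j$, $\zeta_j$ and $R_{j+1}$ are independent. Their laws are $\chi^2_{N-j+1}$, standard Gaussian on $E_{j+1}$, and Wishart on $E_{j+1}$ with $N-j$ degrees of freedom. This proves the claim.

The view therefore depends on $N$ only through the laws of $\sigma_1,\ldots,\sigma_q$. Let $\psi$ be the digamma function. For $\nu \geq 2$ and $\alpha = \nu/2$, the relative entropy of $\chi^2_\nu$ with respect to $\chi^2_{\nu+b}$ is
$$\ln\Gamma(\alpha + b/2) - \ln\Gamma(\alpha) - \frac{b}{2}\psi(\alpha) \leq \frac{b^2}{8}\psi'(\alpha) \leq \frac{b^2}{2\nu},$$
because $\psi'$ is decreasing and $\psi'(\alpha) \leq 2/\alpha$ for $\alpha \geq 1$. When $N = k-1$, the $j$-th product has $\nu = k-j \geq k/2$. By the chain rule, the relative entropy of the two views is at most $qb^2/k$. Pinsker's inequality completes the proof.
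\end{proof}

\end{document}
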